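\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bH}{\mathbf{H}}

\title[Stationary observables for RW: reconstruction]
{Stationary observables for random walks: \\ reconstruction under positive entropy}
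\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K37, 60G50; Secondary 37A35, 37A40}
\keywords{Random walks in random scenery, scenery reconstruction, entropy, global observables.}

\begin{document}

\begin{abstract}
A recurrent nearest neighbor random walk $S_n$ moves through a stationary ergodic coloring $F$ of $\Z$, and only the colors $F(S_n)$ are observed. We prove that if $F$ has positive entropy, then the observations determine $F$ almost surely, up to translation and reflection. No independence or mixing is assumed. Moreover, almost every realization of $F$ can be distinguished from every inequivalent coloring. Both statements can fail in zero entropy. The proof amplifies a very weak initial signal by passing repeatedly to quadratic Birkhoff sums at a nearly squared scale.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation.}
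Suppose that we see the values $F(S_n)$ of an observable along a random walk, but not the walk. The first thing we can learn about $F$ is its mean. Dolgopyat, Lenci and N\'andori \cite{DLN} showed that, for a large class of centered walks, the averages $\frac1N\sum_{n\le N}F(S_n)$ converge in law to the infinite volume average of $F$ whenever the latter exists. Among their main examples are the stationary observables $F(x)=\mathfrak F(\mathfrak T^x\cdot)$ generated by an ergodic transformation $\mathfrak T$. They also noted that finer information about these sums involves products of values of $F$. Here we ask how much information about a stationary observable the sequence $F(S_n)$ contains altogether.

Whether it determines all of $F$ is the scenery reconstruction problem, raised by den Hollander and Keane and by Benjamini and Kesten (see \cite{K98, HS06}). The answer is negative for some exceptional $F$ \cite{L99}, and positive for almost every realization of an iid field on $\Z$ \cite{M99, M05}. Much less is known for dependent fields, and den Hollander and Steif asked how far reconstruction extends beyond the iid case \cite[\S4, Question 8]{HS06}. We show that for nearest neighbor walks on $\Z$ the only hypothesis needed is positive entropy.

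\subsection{Results.}
Let $S_n=X_1+\dots+X_n$, where the $X_k$ are iid with
$$\Prob(X_k=1)=\Prob(X_k=-1)=\fp,\qquad \Prob(X_k=0)=1-2\fp,\qquad 0<\fp\le \tfrac12 .$$
Fix a finite set $\cA$ of colors. A {\em scenery} is an element of $\cA^\Z$. We write $\omega\sim\omega'$ if $\omega'=\omega\circ g$ for an isometry $g$ of $\Z$. Let $P_{\omega,x}$ be the law of the sequence $(\omega(x+S_n))_{n\ge0}$.

Let $F$ be a stationary ergodic random scenery, independent of the walk, and let $h$ be its Kolmogorov--Sinai entropy. The {\em record} is the sequence $Y=(Y_n)_{n\ge 0}$, where $Y_n=F(S_n)$.

\begin{theorem}\label{ThRec}
If $h>0$, there is a Borel map $\mathcal R:\cA^{\N}\to\cA^\Z$, depending on $\fp$ and on the law of $F$, such that $\mathcal R(Y)\sim F$ almost surely.
\end{theorem}

\begin{theorem}\label{ThDist}
If $h>0$, then almost every $F$ has the following property. For every scenery $\omega\not\sim F$ and all $x,x'\in\Z$, the measures $P_{F,x}$ and $P_{\omega,x'}$ are mutually singular.
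\end{theorem}

The restriction to finitely many colors is easily removed.

\begin{corollary}\label{CorK}
Let $\mathfrak T$ be an ergodic automorphism of a standard probability space, and let $\mathfrak F$ be a real random variable which is not measurable with respect to the Pinsker $\sigma$-algebra. Then $F(x)=\mathfrak F(\mathfrak T^x\cdot)$ is almost surely determined by its record, up to an isometry of $\Z$. In particular, this holds for every nonconstant observable of a K-automorphism.
\end{corollary}

The entropy assumption cannot be dropped.

\begin{theorem}\label{ThZero}
There is an aperiodic stationary ergodic scenery with two colors and zero entropy for which the conclusions of Theorems \ref{ThRec} and \ref{ThDist} both fail.
\end{theorem}

\begin{remark}
Let us compare these statements with earlier work.

(A) {\em (Reconstruction)} For iid sceneries on $\Z$, reconstruction is due to Matzinger \cite{M99, M05}. Walks with jumps are treated in \cite{LMM04, LeM08}, and planar sceneries with many colors in \cite{LM02}. The closest result for dependent colors is that of L\"owe and Matzinger \cite{LM03}, who extend the method of \cite{M99} to sceneries whose representation as a path on a tree is transient. Under our hypothesis that path may even be bounded. In addition, the scenery need not be weakly mixing, and the number of occurrences of every finite pattern may have bounded discrepancy.

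(B) {\em (Distinguishing)} Benjamini and Kesten \cite{BK96} proved that a fixed scenery can be distinguished from almost every iid one. In Theorem \ref{ThDist} the exceptional set does not depend on $\omega$. Thus $\omega$ may be chosen after $F$, for example by recoloring one site. Theorem \ref{ThRec} needs a further argument, because a measure from an uncountable pairwise singular family need not be identifiable from one sample.

(C) {\em (Entropy)} Positive entropy of the scenery is also the condition under which the $T,T^{-1}$ process, which records the steps as well as the colors, is known not to be Bernoulli (\cite{Ka82}, see \cite[\S2.4]{HS06}). The example in Theorem \ref{ThZero} is a stationary construction in the spirit of Lindenstrauss \cite{L99}.
\end{remark}

\begin{remark}
The main step is to show that the law of the record at time about $R^2$, known up to an error $R^{-a}$, already confines the scenery near the origin to an exponentially small part of the typical words. For large $a$ this follows by counting subwords (Section \ref{ScScale}). Birkhoff sums of a quadratic function of the record then give the same statement at a scale close to $R^2$, with a smaller $a$ (Sections \ref{ScQuad} and \ref{ScLoc}). After finitely many steps the signal is strong enough to locate the walker in a known scenery. Both theorems follow from this by soft arguments (Section \ref{ScRec}).

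Several ingredients have precedents. The subword count adapts the inversion for periodic sceneries which goes back to Howard \cite{H96}. Recovering the span of a mixture from second moments is familiar from spectral learning of hidden Markov models \cite{HKZ}, and products of local statistics are also used in trace reconstruction. Lemma \ref{LmLearn} is a prediction bound for $\ell^1$-penalized regression (cf.\ \cite{GR04}). The use of conditional probabilities in \S\ref{SSLoc} follows Ornstein and Weiss \cite{OW93}. Lemma \ref{LmEnt} is a Pinsker-type argument; the role of such conditional independence in filtering, and its relation to scenery reconstruction, are discussed in \cite{vH12}.
\end{remark}

\section{The record at one scale.}\label{ScScale}
We assume $h>0$ until the end of Section \ref{ScRec}.

\subsection{Preliminaries.}
Set $(\tau_z\omega)(x)=\omega(x+z)$. A word on an interval is identified with the scenery which has a fixed color $c_0$ at all other sites. For a finite set $\cY$, $\|\cdot\|$ and $\dist$ refer to $\ell^1(\cY)$, and $\langle\cdot,\cdot\rangle$ is the usual pairing. We write $u\perp V$ if $\langle u,v\rangle=0$ for all $v\in V$. Positive constants $c,C$ may change from line to line. All scales below are large and polynomially related. A quantity is {\em negligible} if it is $O(R^{-K})$ for every $K$, uniformly in all sceneries, sites and test functions involved.

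For an integer scale $R$ let
$$n_R=\lfloor R^2/\log^4R\rfloor,\qquad \cY_R=\cA^{n_R+1}.$$
By Azuma's inequality, for each fixed $\epsilon>0$,
\begin{equation}\label{Tail}
\Prob\Big(\max_{k\le 2n_R}|S_k|\ge \epsilon R\Big)\le 2e^{-c\log^4R}.
\end{equation}
Let $\beta^R_y(\omega)\in\ell^1(\cY_R)$ be the law of $(Y_{n_R},\dots,Y_{2n_R})$ under $P_{\omega,y}$, and put
$$Q_R(\omega)=\frac1{2R+1}\sum_{|y|\le R}\beta^R_y(\omega).$$
The superscript is omitted when the scale is $R$. The initial delay $n_R$ makes $\beta_y$ a smooth function of $y$, in the following sense.

\begin{lemma}\label{LmSmooth}
For every word $\omega$ on an interval of length $W\ge R$ there is a subspace $V(\omega)\subset\ell^1(\cY_R)$ of dimension at most $(W/R)\log^5R$ such that
$$\dist(\beta_y(\omega),V(\omega))\le e^{-c\log^2R}\quad\text{for all }y\in\Z.$$
\end{lemma}

\begin{proof}
Let $n=n_R$ and $p_n(x)=\Prob(S_n=x)$. The vector $\beta_y(\omega)$ is the image of $p_n(\cdot-y)$ under a linear $\ell^1$ contraction which does not depend on $y$. Fix $y_0$ and let $y=y_0+z$ with $|z|\le\sqrt n$. Then
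$$p_n(x-y)=\frac1{2\pi}\int_0^{2\pi}(1-2\fp+2\fp\cos\theta)^n e^{i\theta(x-y_0)}e^{-i\theta z}\,d\theta .$$
The points $\theta$ at distance more than $\log R/\sqrt n$ from $\pi\Z$ contribute at most $e^{-c\log^2R}$. Write each remaining point as $\theta_0+\theta'$ with $\theta_0\in\{0,\pi\}$, and replace $e^{-i\theta'z}$ by its Taylor polynomial of degree $\lceil\log^2R\rceil$. Since $|\theta'z|\le\log R$, the error obeys the same bound. By \eqref{Tail} we may restrict to $|x-y_0|\le R$. Hence the functions $p_n(\cdot-y)$ are within $\ell^1$ distance $e^{-c\log^2R}$ of one space of dimension $O(\log^2R)$.

The $R$-neighborhood of the given interval is covered by $O((W/R)\log^2R)$ intervals of length $\sqrt n$. For $y$ outside this neighborhood, \eqref{Tail} shows that $\beta_y(\omega)$ is within the stated distance of the point mass at the constant word.
\end{proof}

\subsection{Typical words.}
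Call a sequence of sets $\cG_R\subset\cA^{[-2R,2R]}$ {\em typical} if $|\cG_R|\le e^{(4h+o(1))R}$ and, almost surely, $F|_{[-2R,2R]}\in\cG_R$ for all large $R$. Recall that random variables tending to zero almost surely are eventually bounded by a deterministic sequence tending to zero. So the Shannon--McMillan--Breiman theorem, applied to each half of the interval, provides a typical sequence.

Let $(\cG_R)$ be typical, and let $R=R(L)\to\infty$ with $R=o(L)$. A {\em tiling} consists of all the intervals $[y-2R,y+2R]\subset[-2L,2L]$ with $y$ in a given class modulo $4R+1$. A tile is {\em good} for $\omega$ if $\omega$ restricted to it is a translate of a word in $\cG_R$. Given $\eta_L\to0$, let $\cG'_L$ be the set of words on $[-2L,2L]$ having a tiling whose good tiles cover all but $\eta_LL$ sites. Fix such a tiling for each word. By the {\em frame} of the word we mean the tiling, the set of good tiles, and the colors outside the good tiles. Then
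\begin{equation}\label{Frames}
\text{there are } e^{o(L)}\text{ frames, and each has at most } L/R \text{ good tiles.}
\end{equation}

\begin{lemma}\label{LmTile}
If $\eta_L\to0$ slowly enough, then $(\cG'_L)$ is typical.
\end{lemma}

\begin{proof}
The bound on the cardinality follows from \eqref{Frames}. The probability that $F|_{[-2R,2R]}\in\cG_R$ for all $R\ge R_0$ tends to one as $R_0\to\infty$. Apply Birkhoff's theorem to each of these events. It follows that the proportion of $y\in[-2L,2L]$ with $(\tau_yF)|_{[-2R(L),2R(L)]}\notin\cG_{R(L)}$ tends to zero almost surely. Now average over the $4R+1$ tilings.
\end{proof}

\subsection{The initial estimate.}
For $a>0$ consider the following property.

\medskip
\noindent$\bH(a)$: {\em There are a typical sequence $(\cG_R)$ and $\delta>0$ such that, for large $R$ and all $q\in\ell^1(\cY_R)$,}
$$\#\{\omega\in\cG_R:\ \|Q_R(\omega)-q\|\le R^{-a}\}\le e^{(4h-\delta)R}.$$

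\begin{proposition}\label{PrBase}
$\bH(a)$ holds for $a>1+2h^{-1}\log(1/\fp)$.
\end{proposition}

\begin{proof}
We work at scale $L$, with the sets $\cG'_L$ obtained from any typical sequence and $R=\lfloor\sqrt L\rfloor$. Let $I=[-L/4,L/4]$ and $\ell=\lceil 2h^{-1}\log L\rceil$. By counting frames and tiles, the words in $\cG'_L$ have at most $e^{(7h/2+o(1))L}$ restrictions to the complement of $I$.

Suppose that $\omega,\omega'$ agree outside $I$ and $\|Q_L(\omega)-Q_L(\omega')\|\le2L^{-a}$. For $v\in\cA^{k+1}$ with $k\le\ell$, let $[v]$ be the corresponding cylinder and
$$\Delta(v)=\sum_x\big(P_{\omega,x}([v])-P_{\omega',x}([v])\big).$$
Only $|x|\le L/2$ contribute. A walk started uniformly in $[-L,L]$ is at such an $x$ at time $n_L$ with probability $1/(2L+1)$, up to a negligible error. Therefore $|\Delta(v)|\le CL^{1-a}<\fp^\ell$.

Count the occurrences of $v$ and of its reversal in $\omega$ on intervals meeting $I$, subtract the same count for $\omega'$, and call the result $d(v)$. A path $\gamma$ of $k$ steps from the origin can produce $v$ only if $v$ assigns colors consistently to its range. In that case let $v_\gamma$ be the resulting word on the range. Pairing $\gamma$ with $-\gamma$, we get
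$$\Delta(v)=\frac12\sum_\gamma\Prob(\gamma)\,d(v_\gamma).$$
For $k=0$ this is $d(v)/2$. For $k\ge1$ the two paths with range of size $k+1$ contribute $\fp^kd(v)$, and for the other paths $v_\gamma$ is shorter than $v$. Since $d$ is integer valued, induction on $k$ gives $d(v)=0$.

Thus every subword of $\omega$ of length $\ell$ meeting $I$ belongs to a list of at most $2L$ words determined by $\omega'$. This leaves at most $(2L)^{L/(2\ell)+2}=e^{(h/4+o(1))L}$ possibilities for $\omega|_I$. So each ball of radius $L^{-a}$ contains the images of at most $e^{(15h/4+o(1))L}$ words in $\cG'_L$.
\end{proof}

\section{Quadratic observables.}\label{ScQuad}
Assume $\bH(a)$, with data $(\cG_R)$ and $\delta$. Put
\begin{equation}\label{Scales}
\kappa=\frac1{20(a+1)},\qquad R=R(L)=\big\lceil L^{1/(2-\kappa)}\big\rceil ,
\end{equation}
and let $(\cG'_L)$ be given by Lemma \ref{LmTile}. Note that $\dim V(\omega)\le R^{1-\kappa/2}$ for words $\omega$ on $[-2L,2L]$.

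Let $\omega$ be such a word and $V_0$ a subspace of $\ell^1(\cY_R)$. A function $\psi:\cY_R\times\cY_R\to[-1,1]$ is a {\em detector} for $(\omega,V_0)$ if
\begin{itemize}
\item[(D1)] $\psi(b,\cdot)\perp V_0$ for all $b$;
\item[(D2)] $|\langle\psi(b,\cdot),\beta_y(\omega)\rangle|\le e^{-\log^{3/2}R}$ for all $b$ and all $|y|>L/4$;
\item[(D3)] $\displaystyle\frac1R\sum_{|y|\le L/4}\langle\psi,\beta_y(\omega)\otimes\beta_y(\omega)\rangle\ge R^{1/5-2a}$.
\end{itemize}

\begin{proposition}\label{PrDet}
There is $\delta'>0$ such that, for large $L$ and every $V_0$ with $\dim V_0\le R^{1-\kappa/2}$, a detector for $(\omega,V_0)$ exists for all but at most $e^{(4h-\delta')L}$ words $\omega\in\cG'_L$.
\end{proposition}

The factor $R^{1/5}$ in (D3) is what will improve the exponent. It comes from the two lemmas in \S\ref{SSTwo}. Together they say that, if there is no detector, then the laws $Q_R$ of a few tiles nearly determine a small subspace containing the laws of many other tiles.

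\subsection{Two lemmas in $\ell^1$.}\label{SSTwo}
We denote the $\ell^1$ norm on $\R^N$ by $|\cdot|_1$. We will use Talagrand's theorem \cite{T90}: if $E$ is a subspace of an $L^1$ space with $\dim E\le D$, where $D\ge2$, then there are $N\le CD\log D$ and a linear map $\jmath:E\to\R^N$ with $\|v\|\le|\jmath v|_1\le2\|v\|$ for all $v\in E$.

\begin{lemma}\label{LmStruct}
Let $V\subset E\subset\ell^1(\cY)$ be subspaces with $\dim E\le D$, and let $\beta_y\in E$ for $y$ in a finite set $I$. Put $M=R^{-1}\sum_{y\in I}\beta_y\otimes\beta_y$ and
$$\eps=\sup\{\langle\psi,M\rangle:\ |\psi|\le1,\ \psi(b,\cdot)\perp V\text{ for all }b\}.$$
For every $\rho>0$ there are $N\le CD\log D$ and $Z:\cY\to\R^N$ with $\sum_b|Z(b)|_1\le2\eps/\rho$ which have the following property. Whenever $R^{-1}\sum_y f(y)^2\le1$, there are $u\in[-1,1]^N$ and $v\in V$ such that
$$\Big\|R^{-1}\sum_yf(y)\beta_y-v-u\cdot Z\Big\|\le\rho/4 .$$
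\end{lemma}

\begin{proof}
Let $\cU=\{w:\cY\to[-1,1],\ w\perp V\}$. By duality, $\dist(q,V)=\max_{w\in\cU}\langle w,q\rangle$. So we can choose $m_b\in M(b,\cdot)+V\subset E$ with $\sum_b\|m_b\|=\eps$. Set $Z(b)=\jmath m_b/\rho$.

Give $\R^I$ the scalar product $(f,g)=R^{-1}\sum_yf(y)g(y)$, and write $e_w(y)=\langle w,\beta_y\rangle$. Let $e_{w_0}/\rho$ be the point of the compact convex set $\{e_w/\rho:w\in\cU\}$ nearest to $f$, and let $g=f-e_{w_0}/\rho$. For every $w\in\cU$,
$$(g,e_w)\le(g,e_{w_0})=\rho\,(g,f-g)\le\rho/4 .$$
Hence $R^{-1}\sum_yg(y)\beta_y$ is within $\rho/4$ of $V$. The remaining part is
$$\frac1{\rho R}\sum_ye_{w_0}(y)\beta_y(b)=\frac1\rho\langle w_0,M(b,\cdot)\rangle=\frac1\rho\langle w_0,m_b\rangle .$$
By the Hahn--Banach theorem there is $u\in[-1,1]^N$ with $u\cdot\jmath m=\langle w_0,m\rangle$ for all $m\in E$. So the last expression equals $u\cdot Z(b)$.
\end{proof}

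\begin{lemma}\label{LmLearn}
Let $V\subset\ell^1(\cY)$ be a subspace and $\cQ$ a finite set of probability vectors on $\cY$. Let $\rho,\theta\in(0,1)$ and $N,m\in\N$ satisfy $\theta\ge3\sqrt{\log(2N)/m}$. There is a family $\mathfrak V$ of at most
$$\Big(|\cQ|\,(3/\theta)^N\,(7/(\rho\theta))^{\dim V}\Big)^m$$
subspaces, each of dimension at most $\dim V+N$, with the following property. Suppose that $q_1,\dots,q_r\in\cQ$ and that
$$\|q_i-v_i-u_i\cdot Z\|\le\rho\quad(1\le i\le r),\qquad\sum_b|Z(b)|_1\le\rho/\theta$$
for some $v_i\in V$, $u_i\in[-1,1]^N$ and $Z:\cY\to\R^N$. Then $\frac1r\sum_i\dist(q_i,V^+)\le11\rho$ for some $V^+\in\mathfrak V$.
\end{lemma}

\begin{proof}
Fix a $\rho$-net of the ball of radius $3/\theta$ in $V$ with at most $(7/(\rho\theta))^{\dim V}$ points. A {\em data set} is a list of $m$ triples $(\bar q_j,\bar v_j,\bar u_j)$, where $\bar q_j\in\cQ$, $\bar v_j$ is in the net, and $\bar u_j\in\theta\Z^N\cap[-1,1]^N$. For each data set and each $b$ choose a minimizer $\hat Z(b)$ of
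\begin{equation}\label{Lasso}
z\mapsto\frac1m\sum_j|\bar q_j(b)-\bar v_j(b)-\bar u_j\cdot z|+2\theta|z|_1 .
\end{equation}
Let $V^+$ be spanned by $V$ and the $N$ coordinate functions of $\hat Z$. These spaces form $\mathfrak V$.

Given $q_i,v_i,u_i,Z$, take $i_1,\dots,i_m$ independent and uniform in $\{1,\dots,r\}$, and let $\epsilon_j$ be independent random signs. Symmetrization and the contraction principle \cite[Theorem 4.12]{LT91} give
$$\E\sup_{|z|_1\le1}\Big(\frac1r\sum_i|u_i\cdot z|-\frac1m\sum_j|u_{i_j}\cdot z|\Big)
\le2\,\E\Big|\frac1m\sum_j\epsilon_ju_{i_j}\Big|_\infty\le2\sqrt{\frac{2\log(2N)}m}\le\theta .$$
Fix indices for which the supremum is at most $\theta$. Note that $\|v_i\|\le3/\theta$. Choose a data set with $\bar q_j=q_{i_j}$, $\|\bar v_j-v_{i_j}\|\le\rho$ and $|\bar u_j-u_{i_j}|_\infty\le\theta$. Then
\begin{equation}\label{Unif}
\frac1r\sum_i|u_i\cdot z|\le\frac1m\sum_j|\bar u_j\cdot z|+2\theta|z|_1\quad\text{for all }z\in\R^N .
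\end{equation}
Moreover, $e(b)=\frac1m\sum_j|\bar q_j(b)-\bar v_j(b)-\bar u_j\cdot Z(b)|$ satisfies $\sum_be(b)\le3\rho$. Comparing the values of \eqref{Lasso} at $\hat Z(b)$ and $Z(b)$, we find
$$\frac1m\sum_j|\bar u_j\cdot(\hat Z(b)-Z(b))|\le2e(b)+2\theta|Z(b)|_1-2\theta|\hat Z(b)|_1 .$$
By \eqref{Unif}, therefore,
$$\frac1r\sum_i|u_i\cdot(\hat Z(b)-Z(b))|\le2e(b)+4\theta|Z(b)|_1 .$$
The sum of the right hand side over $b$ is at most $10\rho$. Since $v_i+u_i\cdot\hat Z\in V^+$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{PrDet}.}
We count the words $\omega\in\cG'_L$ with no detector. Fix the frame. Call a good tile {\em central} if it lies in $[-L/8,L/8]$. The number $r$ of central tiles is at least $L/(20R)$. Fix also the contents of the other good tiles. This determines the word $\omega^{\rm out}$ obtained from $\omega$ by painting the central tiles with $c_0$, and hence the space
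$$V=V_0+V(\omega^{\rm out}).$$
By \eqref{Tail} and Lemma \ref{LmSmooth}, every $\psi$ with $|\psi|\le1$ and $\psi(b,\cdot)\perp V$ for all $b$ satisfies (D1) and (D2). So every such $\psi$ violates (D3).

Apply Lemma \ref{LmStruct} with $I=[-L/4,L/4]$, $E=V+V(\omega)$ and $\rho=R^{-a}/50$, replacing each $\beta_y(\omega)$ by a nearest point of $V(\omega)$. The replacement causes negligible errors, so $\eps\le2R^{1/5-2a}$. Let $\zeta_i\in\cG_R$ be the word on the $i$-th central tile and $y_i$ the center of that tile. By \eqref{Tail}, $Q_R(\zeta_i)$ differs negligibly from $R^{-1}\sum_yf_i(y)\beta_y(\omega)$, where $f_i=\frac R{2R+1}1_{[y_i-R,y_i+R]}$. After adding zero coordinates to $Z$, we conclude that the vectors $q_i=Q_R(\zeta_i)$ satisfy the hypothesis of Lemma \ref{LmLearn} with
$$\cQ=Q_R\big(\cA^{[-2R,2R]}\big),\qquad N=\lfloor R^{1-\kappa/3}\rfloor,\qquad m=\lfloor\sqrt R\rfloor,\qquad\theta=R^{-6/25}.$$
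Indeed, $2\eps/\rho\le\rho/\theta$ for large $R$, because $1/5<6/25$.

The family $\mathfrak V$ depends only on $V$, and $|\mathfrak V|\le e^{CR^{3/2}}=e^{o(L)}$. For some $V^+\in\mathfrak V$, at least half of the central tiles satisfy
\begin{equation}\label{Near}
\dist(Q_R(\zeta_i),V^+)\le22\rho<R^{-a}/2 .
\end{equation}
The ball of radius $2$ in $V^+$ has an $(R^{-a}/2)$-net with at most $(9R^a)^{\dim V^+}=e^{o(R)}$ points. By $\bH(a)$, at most $e^{(4h-\delta/2)R}$ words in $\cG_R$ satisfy \eqref{Near}.

Altogether there are $e^{o(L)}$ choices for the frame, for the element of $\mathfrak V$, and for the set of tiles satisfying \eqref{Near}. Each of these tiles has at most $e^{(4h-\delta/2)R}$ possible contents, and each other good tile has at most $e^{(4h+o(1))R}$. By \eqref{Frames} the total is at most $e^{(4h-\delta/80+o(1))L}$. Take $\delta'=\delta/100$. \qed

\section{Locating the walker.}\label{ScLoc}
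\subsection{Birkhoff sums of a detector.}
We keep the notation \eqref{Scales} and put
$$n=n_R,\qquad J=\lfloor n_L/(8n)\rfloor,\qquad\lambda=\sqrt J\log R .$$
Thus $\sqrt J$ is comparable to $L/R$. Given a detector $\psi$, define the following functions of the record:
$$\psi_t=\psi\big((Y_{t+n},Y_{t+n-1},\dots,Y_t),\,(Y_{t+3n},\dots,Y_{t+4n})\big),\qquad
\Psi_{t,j}=\sum_{i=0}^{j-1}\psi_{t+4ni}.$$
The first argument of $\psi$ is read backwards. Let $A_t$ be the event that $\max_{j\le J}|\Psi_{t,j}|>\lambda$. Let $\Psi^*_t$ be the value of $\Psi_{t,j}$ at the first $j\le J$ with $|\Psi_{t,j}|>\lambda$, or at $j=J$ if there is none. Both $A_t$ and $\Psi^*_t$ depend only on the record during $[t,t+n_L/2]$, and $|\Psi^*_t|\le\lambda+1$.

Write $\Q_\omega$ for the probability under which the scenery is $\omega$ and the walk starts uniformly in $[-L,L]$. We use the same symbols for probabilities and their expectations.

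\begin{lemma}\label{LmSums}
Let $\psi$ be a detector for $(\omega,V(\omega'))$.
\begin{itemize}
\item[(a)] $P_{\omega',x}(A_t)$ and $P_{\omega',x}(\Psi^*_t)$ are negligible for all $x$ and $t$.
\item[(b)] $P_{\omega,x}(A_0)$ is negligible for $|x|>L/2$.
\item[(c)] $\Q_\omega(\Psi_{n_L,J})\ge c\sqrt J\,R^{1/5-2a}$.
\item[(d)] If $P_{\omega,x}(A_0)\le\frac12$ for all $x$, then $P_{\omega,x}(\max_{j\le J}|\Psi_{0,j}|)\le2(\lambda+1)$ for all $x$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cF_t$ be the filtration of the walk. If the scenery is $\xi$ and the walk is at $y$ at time $t+2n$, then
$$\E(\psi_t\,|\,\cF_{t+2n})=\langle\psi(b,\cdot),\beta_y(\xi)\rangle,\qquad b=(Y_{t+n},\dots,Y_t).$$
For $\xi=\omega'$ this is negligible by (D1) and Lemma \ref{LmSmooth}. So $j\mapsto\Psi_{t,j}$ differs negligibly from a martingale with bounded increments, and (a) follows from Azuma's inequality and optional stopping. By (D2), the same argument applies to $\xi=\omega$ while the walk avoids $[-L/4,L/4]$. With \eqref{Tail} at scale $L$, this gives (b).

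For (c), let $t\le2n_L$ and decompose $\Q_\omega(\psi_t)$ according to the position $y$ at time $t+2n$. The sites $|y|>L/4$ make a negligible contribution by (D2). Up to negligible errors, the law of the position at time $t$ has constant weight $1/(2L+1)$ on $[-3L/4,3L/4]$. For the remaining $y$ we may therefore replace this law by $1/(2L+1)$ times counting measure. Counting measure is reversible, so the forward and backward records from $y$ are then independent, with law $P_{\omega,y}$. Consequently
$$\Q_\omega(\psi_t)=\frac1{2L+1}\sum_{|y|\le L/4}\langle\psi,\beta_y(\omega)\otimes\beta_y(\omega)\rangle$$
up to a negligible error. Sum over the $J$ values of $t$, and use (D3) and $JR/L\ge c\sqrt J$.

Finally, let $K\le J$ be the supremum over $x$ of the expectation in (d). The Markov property at the end of the first block for which $|\Psi_{0,j}|>\lambda$ gives $K\le\lambda+1+K/2$.
\end{proof}

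\subsection{Improving the exponent.}

\begin{proposition}\label{PrAll}
$\bH(a)$ holds for every $a>0$.
\end{proposition}

\begin{proof}
By Proposition \ref{PrBase}, it is enough to show that $\bH(a)$ implies $\bH(a')$ whenever $a'>0$ and $a'\ge a-1/20$. By \eqref{Scales},
\begin{equation}\label{Exp}
L^{-a'}\le CR^{3/20-2a}.
\end{equation}
Consider a ball of radius $L^{-a'}$ which contains $Q_L(\omega')$ for some $\omega'\in\cG'_L$. We claim that no word $\omega$ with $Q_L(\omega)$ in this ball has a detector for $(\omega,V(\omega'))$. Then $\bH(a')$ follows from Proposition \ref{PrDet}.

Suppose there is a detector. The event $A=\bigcup_{n_L\le t\le3n_L/2}A_t$ and the variable $\Psi^*_{n_L}$ depend only on the record during $[n_L,2n_L]$. Since $\|Q_L(\omega)-Q_L(\omega')\|\le2L^{-a'}$, Lemma \ref{LmSums}(a) gives
\begin{equation}\label{Close}
\Q_\omega(A)\le3L^{-a'},\qquad|\Q_\omega(\Psi^*_{n_L})|\le3(\lambda+1)L^{-a'}.
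\end{equation}
Under $\Q_\omega$, a site $|x|\le L/2$ is visited during $[n_L,3n_L/2]$ with probability at least $c\sqrt{n_L}/L\ge c\log^{-2}L$. The strong Markov property yields $P_{\omega,x}(A_0)\le CL^{-a'}\log^2L\le\frac12$. The other sites are covered by Lemma \ref{LmSums}(b), so part (d) of that lemma applies. Using it at the stopping time in the definition of $\Psi^*_{n_L}$, we get
$$|\Q_\omega(\Psi_{n_L,J}-\Psi^*_{n_L})|\le2(\lambda+1)\,\Q_\omega(A).$$
Together with \eqref{Close} and \eqref{Exp}, this shows that
$$|\Q_\omega(\Psi_{n_L,J})|\le C\sqrt J\,R^{3/20-2a}\log R,$$
which contradicts Lemma \ref{LmSums}(c) for large $L$.
\end{proof}

\subsection{Localization.}\label{SSLoc}
For a scenery $\omega$ define the infinite measure
$$\mu_\omega=\sum_{x\in\Z}P_{\omega,x}$$
on $\cA^\N$. It is invariant under the shift $\sigma$. In general it may take only the values $0$ and $\infty$. The next result excludes this for $\omega=F$.

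Let $\iota(F)$ be minus the logarithm of the conditional probability of the observed color $F(0)$, given $F|_{(-\infty,-1]}$. Then $\E\,\iota(F)=h$.

\begin{proposition}\label{PrLoc}
For almost every $F$ and every $\epsilon>0$ there is a Borel set $B\subset\cA^\N$ with $P_{F,0}(B)>1-\epsilon$ and $\mu_F(B)<\infty$.
\end{proposition}

\begin{proof}
We use $\bH(a)$ with $a=1/20$. For a large $|x|$, let $L$ be the power of two with $L^2\le|x|<4L^2$. Let $\omega=F|_{[-2L,2L]}$, and let $\omega_x$ be the restriction of $F$ to the interval of radius $L^{1+\kappa/5}$ about $x$. These two intervals are disjoint, and $\dim V(\omega_x)\le CR^{1-3\kappa/5}\log^5R\le R^{1-\kappa/2}$.

{\it Step 1: almost surely, $(\omega,V(\omega_x))$ has a detector for all large $|x|$.}
Let $x<0$; the other case is symmetric. Given $F|_{(-\infty,-2L)}$, the conditional probability of the observed word $\omega$ is $\exp(-\sum_{|y|\le2L}\iota(\tau_yF))$. Let $E_L$ be the event that $\omega\in\cG'_L$ and that this probability is at most $e^{-(4h-\delta'/2)L}$. By typicality and Birkhoff's theorem, $E_L$ holds for all large $L$ almost surely. The conditioning determines $\omega_x$, and so determines the set of at most $e^{(4h-\delta')L}$ exceptional words in Proposition \ref{PrDet}. Hence the probability that $E_L$ holds and there is no detector is at most $e^{-\delta'L/2}$. This is summable in $x$.

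From now on fix such an $F$, and a detector for each large $|x|$. Put $T=L^{2+\kappa/5}$ and $B_x=\bigcup_{t\le T}A_t$. A walk from $x$ leaves the domain of $\omega_x$ within time $2T$ with negligible probability. So Lemma \ref{LmSums}(a) gives, for large $|x|$,
\begin{equation}\label{Alarm}
P_{F,x}(B_x)\le|x|^{-2}.
\end{equation}

{\it Step 2: $P_{F,0}$-almost surely, $B_x$ occurs for all large $|x|$.}
Lemma \ref{LmSums}(c) now gives $\Q_\omega(\Psi_{n_L,J})\ge c\sqrt JR^{1/10}$, which exceeds $2(\lambda+1)$. By parts (d) and (b), there is a site $|x_*|\le L/2$ with $P_{\omega,x_*}(A_0)>\frac12$. By \eqref{Tail}, $P_{F,x_*}(A_0)\ge\frac13$.

Divide the trajectory into rounds. In each round the walk first makes $n_L$ steps, and then continues until it has visited both $L$ and $-L$. In the second part of round $i$ it visits $x_*$, for the first time at $t_i$, say. The event $A_{t_i}$ has conditional probability at least $\frac13$ given $\cF_{t_i}$, and it is decided before time $t_{i+1}$. With $k=\lceil\log^2L\rceil$, the probability that none of $A_{t_1},\dots,A_{t_k}$ occurs is at most $(2/3)^k$. This is summable in $x$.

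A round lasts longer than $s$ with probability at most $CL/\sqrt s$. So the first $k$ rounds last longer than $T$ with probability at most $Ck^{3/2}L^{-\kappa/10}$. This event depends on $L$ but not on $x$, and its probability is summable over the powers of two. The Borel--Cantelli lemma completes Step 2.

By Step 2 and \eqref{Alarm}, we can take $B=\bigcap_{|x|\ge x_0}B_x$ with $x_0$ large.
\end{proof}

\begin{corollary}\label{CorEst}
There are a Borel set $\mathcal D\subset\cA^\Z\times\cA^\N$, invariant under translations of the first coordinate, and a Borel map $\hat x:\mathcal D\to\Z$, such that $(F,Y)\in\mathcal D$ almost surely and
$$\hat x(\tau_z\omega,\mathbf y)=\hat x(\omega,\mathbf y)-z.$$
\end{corollary}

\begin{proof}
Let $l_k(x)$ be the $P_{\omega,x}$-probability of the cylinder given by the first $k$ symbols of $\mathbf y$. Call $x$ {\em optimal} if $l_k(x)>0$ for all $k$ and $\limsup_kl_k(x')/l_k(x)\le1$ for all $x'$. Let $\mathcal D$ consist of the pairs whose set of optimal sites is finite and nonempty, and let $\hat x$ be the smallest optimal site.

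Under $P_{F,0}$, the ratio $l_k(x)/l_k(0)$ converges almost surely to the density $\varrho(x)$ of the absolutely continuous part of $P_{F,x}$. For $B$ as in Proposition \ref{PrLoc}, the integral of $\sum_x\varrho(x)$ over $B$ is at most $\mu_F(B)$. Thus $\sum_x\varrho(x)<\infty$ almost surely. Since $\varrho(0)=1$, the optimal sites are exactly the finitely many maximizers of $\varrho$.
\end{proof}

\section{Distinguishing and reconstruction.}\label{ScRec}
\subsection{Proof of Theorem \ref{ThDist}.}
We begin with two observations.

\begin{lemma}\label{LmSym}
Almost surely, no isometry $g\ne\mathrm{id}$ of $\Z$ satisfies $F(gy)=F(y)$ for all but finitely many $y$.
\end{lemma}

\begin{proof}
Replacing $g$ by its inverse if necessary, we may assume that $gy<y$ for large $y$. Fix $y_0$, and let $E$ be the event that $F(gy)=F(y)$ for all $y\ge y_0$. By L\'evy's zero-one law, $\Prob(E\,|\,F|_{(-\infty,y)})\to1$ almost surely on $E$. Hence $\iota(\tau_yF)\to0$ on $E$. But the averages of $\iota(\tau_yF)$ tend to $h>0$, so $\Prob(E)=0$.
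\end{proof}

\begin{lemma}\label{LmHopf}
If $P_{\omega,x}$ and $P_{\omega',x'}$ are not mutually singular, then $\mu_\omega=\mu_{\omega'}$.
\end{lemma}

\begin{proof}
The shift on paths of the walk, started from counting measure, is conservative and ergodic. Fix a Borel set $B\subset\cA^\N$. By Hopf's ratio ergodic theorem \cite[\S2.2]{A97}, the ratio of $\sum_{k<n}1_B(\sigma^kY)$ to the number of visits to $0$ before time $n$ tends almost surely to $\mu_\omega(B)\in[0,\infty]$. By Kesten's law of the iterated logarithm \cite{K65}, that number of visits divided by $\sqrt{n\log\log n}$ has a deterministic upper limit $c_\fp\in(0,\infty)$. Therefore
$$\limsup_{n\to\infty}\frac1{\sqrt{n\log\log n}}\sum_{k<n}1_B(\sigma^kY)=c_\fp\,\mu_\omega(B)\qquad P_{\omega,x}\text{-almost surely}.$$
The left hand side is a function of the record alone, and the lemma follows.
\end{proof}

Fix $F$ satisfying Proposition \ref{PrLoc} and Lemma \ref{LmSym}. Suppose that $P_{F,x}$ and $P_{\omega,x'}$ are not mutually singular, so that $\mu_F=\mu_\omega=:\mu$. For a Borel set $B$ define $f_B(z)=P_{F,z}(B)$ and $f'_B(z)=P_{\omega,z}(B)$. If $\mu(B)<\infty$, these functions lie in $\ell^1(\Z)\subset\ell^2(\Z)$. For a cylinder $A=[c_1,\dots,c_k]$, reversibility gives
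$$\langle f_A,f_B\rangle=\mu\big([c_k,\dots,c_1]\cap\sigma^{-(k-1)}B\big)=\langle f'_A,f'_B\rangle .$$
The outer expressions are finite measures in $A$, so they agree for all Borel sets $A$.

Consequently, $f_B\mapsto f'_B$ extends to an isometry $U$ on the closed span $K\subset\ell^2(\Z)$ of the functions $f_B$ with $\mu(B)<\infty$. By Proposition \ref{PrLoc}, $K\ne\{0\}$. Let $\Pi$ be the transition operator of the walk, and let $D_c$ and $D'_c$ be multiplication by $1_{\{F=c\}}$ and $1_{\{\omega=c\}}$. We have $\Pi f_B=f_{\sigma^{-1}B}$ and $D_cf_B=f_{B\cap[c]}$, and the same relations hold with primes. These operators are self-adjoint, so both $K$ and $K^\perp$ are invariant under $\Pi$ and $D_c$. Extend $U$ by zero on $K^\perp$. Then $U$ is a nonzero bounded operator with
\begin{equation}\label{Inter}
U\Pi=\Pi U,\qquad UD_c=D'_cU\quad(c\in\cA).
\end{equation}

In Fourier variables $\Pi$ is multiplication by $1-2\fp+2\fp\cos\theta$, whose level sets are the pairs $\{\theta,-\theta\}$. The first relation in \eqref{Inter} thus implies $\widehat{Uf}(\theta)=\hat\alpha(\theta)\hat f(\theta)+\hat\gamma(\theta)\hat f(-\theta)$ with bounded $\hat\alpha,\hat\gamma$. In other words, the matrix of $U$ is
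$$U(z,y)=\alpha(z-y)+\gamma(z+y),\qquad\alpha,\gamma\in\ell^2(\Z).$$
The second relation says that $\omega(z)=F(y)$ whenever $U(z,y)\ne0$.

If $\alpha(k)\ne0$, then $U(y+k,y)\to\alpha(k)$ as $|y|\to\infty$. So $\omega(y+k)=F(y)$ for all but finitely many $y$. In the same way, $\gamma(k)\ne0$ implies that $\omega(k-y)=F(y)$ for all but finitely many $y$. By Lemma \ref{LmSym}, exactly one of the numbers $\alpha(k),\gamma(k)$, $k\in\Z$, is nonzero. The corresponding identity then holds for every $y$, and $\omega\sim F$. \qed

\subsection{Proof of Theorem \ref{ThRec}.}
Extend the walk to all $n\in\Z$, with $S_0=0$, and set $Y^-_n=(Y_n,Y_{n-1},\dots)$. The sequence $(\tau_{S_n}F,Y^-_n)$ is stationary, and each term has the law of $(F,Y)$. It therefore suffices to reconstruct $F$ from $Y^-_0$.

With $\hat x$ from Corollary \ref{CorEst}, define
$$\Theta(\omega,\mathbf y)=\tau_{\hat x(\omega,\mathbf y)}\omega,\qquad\Phi_n=\Theta(\tau_{S_n}F,Y^-_n).$$
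The value of $\Theta$ does not change when $\omega$ is translated. All the $\Phi_n$ are translates of $F$, and so
\begin{equation}\label{Update}
\Phi_m=\Theta(\Phi_n,Y^-_m)\quad\text{for all }m,n .
\end{equation}

\begin{lemma}\label{LmEnt}
Given $Y^-_0$, the future $(Y_n)_{n\ge0}$ is independent of $\Phi_0$.
\end{lemma}

\begin{proof}
Write $Y_1^n=(Y_1,\dots,Y_n)$, and define $X_1^n$ similarly. Let $H$ and $I$ denote Shannon entropy and mutual information. Put $h_0=H(Y_1|Y^-_0)$ and $h_1=H(Y_1|Y^-_0,\Phi_0)$, so that $h_1\le h_0$. By \eqref{Update}, for $j\ge0$ the pairs $(Y^-_j,\Phi_0)$ and $(Y^-_j,\Phi_j)$ generate the same $\sigma$-algebra. Stationarity and the chain rule now give
$$H(Y_1^n|Y^-_0)=nh_0,\qquad H(Y_1^n|Y^-_0,\Phi_0)=nh_1 .$$
Since $Y^-_0$ and $\Phi_0$ are functions of $F$ and the past steps,
$$nh_1\ge H(Y_1^n|F)=H(Y_1^n)-I(F;Y_1^n)\ge nh_0-I(F;Y_1^n).$$
The steps are independent of $F$, and the expected number of sites visited by time $n$ is $O(\sqrt n)$. Hence
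$$I(F;Y_1^n)\le I(F;Y_1^n\,|\,X_1^n)\le H(Y_1^n|X_1^n)\le C\sqrt n .$$
It follows that $h_1=h_0$. So $I(Y_1^n;\Phi_0\,|\,Y^-_0)=0$ for every $n$.
\end{proof}

Let $\nu$ be the conditional law of $(Y_n)_{n\ge0}$ given $Y^-_0$. Given $F$ and the past steps, the future has law $P_{F,0}=P_{\Phi_0,z}$, where $z=-\hat x(F,Y^-_0)$. Let $\pi_{\Phi_0,Y^-_0}$ be the conditional law of $z$ given $(\Phi_0,Y^-_0)$. By Lemma \ref{LmEnt}, almost surely
\begin{equation}\label{Mix}
\nu=\sum_z\pi_{\Phi_0,Y^-_0}(z)\,P_{\Phi_0,z}.
\end{equation}

Take an independent uniform variable $\upsilon$ and a Borel map $\Lambda$ such that $\Phi'=\Lambda(Y^-_0,\upsilon)$ has the same conditional law given $Y^-_0$ as $\Phi_0$. Then \eqref{Mix} also holds almost surely with $\Phi'$ in place of $\Phi_0$. Thus $\nu$ is both a countable mixture of the measures $P_{F,z}$ and a countable mixture of the measures $P_{\Phi',z}$. Some measure in the first family is therefore not singular to some measure in the second. By Theorem \ref{ThDist}, $\Phi'\sim F$ almost surely. By Fubini's theorem, we can take $\mathcal R=\Lambda(\cdot,\upsilon_0)$ for a suitable fixed $\upsilon_0$. \qed

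\subsection{Proof of Corollary \ref{CorK}.}
Some set $\{\mathfrak F\le s\}$ is not in the Pinsker $\sigma$-algebra. Hence there are Borel maps $\chi_1,\chi_2,\dots$ from $\R$ to finite sets such that $\chi_1\circ F$ has positive entropy, each $\chi_k$ is a function of $\chi_{k+1}$, and together they separate points. Theorem \ref{ThRec} produces sceneries $F_k\sim\chi_k\circ F$ from the record. By Lemma \ref{LmSym}, there is exactly one isometry which aligns the $\chi_1$-colors of $F_k$ with $F_1$. After these alignments, $F_k=\chi_k\circ F\circ g$ with the same $g$ for all $k$. This determines $F\circ g$. \qed

\section{A counterexample with zero entropy.}
This section contains the proof of Theorem \ref{ThZero}. Let $M_k=100^{k+1}$, $q_0=1$ and $q_{k+1}=M_kq_k$. Let $g$ be Haar distributed in the odometer $G=\varprojlim\Z/q_k\Z$, which contains $\Z$ as a dense null subgroup. For $g\notin\Z$ put
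$$v(g)=\max\{k:g\equiv0\bmod q_k\},\qquad F_g(x)=(-1)^{v(g+x)}.$$
This scenery is stationary and ergodic, with zero entropy.

It also determines $g$, and so it is aperiodic. Indeed, suppose that $g\bmod q_k$ is known. There are sites with $g+x\equiv0\bmod q_k$ and color $(-1)^{k+1}$, and each of them satisfies $g+x\equiv0\bmod q_{k+1}$. Since $F_g(-x)=F_{-g}(x)$, we conclude that $F_g\sim F_{g'}$ only if $g'\in\pm g+\Z$.

Put $z_k=\sum_{j\ge k}2q_j\in G$. We have $z_1\notin\Z$, and almost surely $2g+z_1\notin\Z$. Thus $F_g\not\sim F_{g+z_1}$ almost surely.

We couple two walkers in $G$, started at $g$ and $g+z_1$, in stages $k=1,2,\dots$. At the start of stage $k$ their difference is $z_k$. They take equal steps until their positions are $0$ modulo $q_k$. Then they take opposite steps until the first one has advanced by $q_k$, at which time the difference is $z_{k+1}$. Conditionally on $g$, each walker is a copy of our random walk.

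During stage $k$ the two positions agree modulo $q_k$ up to sign. The walkers therefore see the same colors, unless one of them visits a point which is $0$ modulo $q_{k+1}$. Let $W$ be the number of multiples of $q_k$ by which the first walker retreats in the second part of the stage. Then $\Prob(W\ge w)\le1/w$, and together the walkers visit at most $2(W+2)$ points which are $0$ modulo $q_k$. Their displacements up to the end of the stage depend on $g$ only through $g\bmod q_k$. So each of these points is $0$ modulo $q_{k+1}$ with conditional probability $1/M_k$. The records thus differ during stage $k$ with probability at most
$$\E\min\big(1,\,2(W+2)/M_k\big)\le7M_k^{-1/2}.$$
Summing over $k\ge1$, we see that the two entire records coincide with probability greater than $9/10$.

Both sceneries have the law of $F_g$, and they are almost surely inequivalent. Hence no reconstruction map exists. Moreover, $P_{F_g,0}$ and $P_{F_{g+z_1},0}$ fail to be mutually singular for a set of $g$ of positive measure. \qed

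\section{Conclusions.}
The law of large numbers extracts one number from the values of a stationary observable along a random walk. On $\Z$, positive entropy guarantees that these values contain the whole observable. The proof uses the law of the scenery only through the ergodic theorem and the counting of typical words. Once the walker can be located in a known scenery, the infinite invariant measure $\mu_F$ has sets of finite positive measure, and it identifies $F$ up to isometry.

Three questions are left open. First, the map in Theorem \ref{ThRec} is only shown to be measurable, and we obtain no bound on the time needed to recover a given finite piece. Second, the nearest neighbor assumption is essential to our proof of Proposition \ref{PrBase}, and we do not know for which walks with jumps positive entropy suffices. Third, the amplification in Section \ref{ScLoc} exploits the fact that a walk of length $L^2$ visits a typical site in its range about $L$ times. In the plane this number is only logarithmic, and our argument does not decide whether every ergodic scenery of positive entropy on $\Z^2$ can be reconstructed.

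\end{document}
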